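\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\dif}{\mathrm{d}}
\newcommand{\re}{\operatorname{Re}}

\title[Shock layers of arbitrary amplitude]
{Spectral stability of ideal-gas shock layers of arbitrary amplitude}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that shock layers of the one-dimensional compressible
Navier--Stokes equations for an ideal polytropic gas are spectrally stable,
whatever their amplitude, for adiabatic index $1<\gamma\le 3$ and ratio
$0<\nu/\mu\le 5$ of heat conduction to viscosity. Nonlinear stability
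follows by known results. This range contains the range
$[1.2,3]\times[0.2,5]$ on which Humpherys, Lyng, and Zumbrun observed
stability numerically. Earlier proofs required the shock to be either
sufficiently weak or, for a smaller set of parameters, sufficiently strong.
The proof is an energy estimate with explicit weights and involves no
numerical computation. The cases $\gamma>3$ and $\nu/\mu>5$ remain open.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

It has long been asked whether a shock layer in an ideal gas survives small
disturbances no matter how strong the shock is. The layers in question are
traveling waves
$$
(v,u,E)(x,t)=\bar U(x-st),\qquad \bar U(\pm\infty)=U_\pm,
$$
of the compressible Navier--Stokes equations \eqref{ns}. Gilbarg \cite{Gi}
showed that they exist at every amplitude. By the work of Mascia and Zumbrun
\cite{MZ1,MZ2}, nonlinear stability follows once an associated Evans function
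is known not to vanish in the closed right half-plane. The difficulty is to
verify this spectral condition.

For weak shocks the condition is well understood, through energy estimates
\cite{MN,KM,Go,HuZ} and through singular perturbation methods \cite{FS,PZ}.
For the isentropic equations much is also known at large amplitude. Besides
the Evans-function studies \cite{BHRZ,HLZ}, there are energy estimates, based
on an effective velocity, that hold for all amplitudes \cite{VY,HH}.

For the full equations, Humpherys, Lyng, and Zumbrun \cite{HLyZ} proved that
the Evans function converges in the strong-shock limit and that unstable
eigenvalues are uniformly bounded. They then computed winding numbers on a
mesh of parameters and found stability at all amplitudes for
$\gamma\in[1.2,3]$ and $\nu/\mu\in[0.2,5]$. Here $\gamma$ is the adiabatic
index, $\mu$ the viscosity, and $\nu$ the heat conductivity divided by the
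specific heat. They pointed out that these computations are not a proof.

Recently, Humpherys \cite{H} proved by an energy estimate that the
\emph{limiting} Evans function of \cite{HLyZ} has no zero in $\re\lambda\ge0$
when $(\gamma,\nu/\mu)$ lies in an explicit proper subset of
$(1,3)\times(2/3,5)$. The upper bound on $\nu/\mu$ there is about $2.47$ for a
diatomic gas and $2.94$ for a monatomic gas. By continuity he obtained
stability of shocks whose Mach number exceeds an unspecified threshold. To our
knowledge, the amplitudes between the weak and the very strong regimes have
remained open, even for air.

In this paper we remove the restriction on amplitude and enlarge the set of
parameters.

\begin{theorem}\label{main}
Let $1<\gamma\le3$ and $0<\nu/\mu\le5$. Then every shock layer of \eqref{ns}
is spectrally stable. That is, the linearized operator about the layer has no
eigenvalue in $\{\re\lambda\ge0\}\setminus\{0\}$, and the integrated Evans
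function $D(\lambda)$ has no zero in $\{\re\lambda\ge0\}$.
\end{theorem}

\begin{corollary}\label{nonlinear}
For each such layer $\bar U$ there are $C,\eta_0>0$ with the following
property. If $\eta:=\|U_0-\bar U\|_{L^1\cap H^3}\le\eta_0$, then \eqref{ns}
has a global solution $\tilde U$ with data $U_0$, and there is a shift $x_0(t)$
such that
$$
\|\tilde U(\cdot,t)-\bar U(\cdot-st-x_0(t))\|_{L^p}
\le C\eta\,(1+t)^{-\frac12(1-\frac1p)},\qquad 2\le p\le\infty .
$$
\end{corollary}

Thus the numerical conclusion of \cite{HLyZ} holds on the whole range studied
there. Under Stokes' hypothesis $\nu/\mu=3\gamma/(4\,{\rm Pr})$, so the
condition on $\nu/\mu$ says that the Prandtl number is at least $3\gamma/20$.
Additional bulk viscosity only decreases $\nu/\mu$.

\subsection{Discussion and open problems}\label{discussion}
We take from \cite{H} two ideas introduced there for the limiting profile.
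The first is a change of unknowns that measures velocity in units of the
translation mode and removes the mass perturbation from the heat equation. The
second is to describe the profile only through an invariant interval for a
ratio of slopes. Lemmas \ref{newvars} and \ref{slopes} are finite-amplitude
versions of these. Weighted estimates for integrated perturbations go back to
\cite{MN,KM,Go}, and a thermal weight that follows the profile is also used in
\cite{H}.

What is new is the choice of weights \eqref{weights}. They symmetrize the
equations exactly at both endstates of every shock. When $\nu/\mu>\gamma$, the
weight on the mass and momentum equations contains the ratio of internal
energy to stress, which we show to be decreasing. With these weights the
amplitude drops out of the problem. Positivity of the energy form becomes an
elementary inequality in four nonnegative numbers whose sum is one. Neither the
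small-amplitude theory nor the strong-shock limit is used, and we do not
consider the nonphysical limiting profile itself.

One expects stability for all $\gamma>1$ and all $\nu/\mu>0$, and we have not
proved this. The bound $\gamma\le3$ gives the right sign to the term
$\frac{3-\gamma}{2}\sigma\sigma'|W|^2$ in \eqref{local}. The bound on $\nu/\mu$
comes from a cross term between the two diffusions. Our weights control that
term for $\nu/\mu\le3+2\sqrt2$, and the value $5$ leaves room for the terms of
lower order. We have no indication of instability beyond either bound.
Temperature-dependent transport coefficients and multidimensional
perturbations, studied numerically in \cite{HLyZ} and \cite{HLyZ2}, are also
outside the scope of this paper.

\subsection{Plan of the paper}
Section \ref{prelim} contains the equations and the bounds on the profile. In
Section \ref{formulation} we rewrite the eigenvalue problem and treat
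$\lambda=0$. In Section \ref{energy} we derive the energy identity and choose
the weights. Section \ref{coercive} contains the main estimate, and Section
\ref{proofs} completes the proofs.

\section{Preliminaries}\label{prelim}

We consider, in Lagrangian coordinates, the system
\begin{equation}\label{ns}
\begin{gathered}
v_t-u_x=0,\qquad u_t+p_x=\Big(\frac{\mu u_x}{v}\Big)_x,\\
E_t+(pu)_x=\Big(\frac{\mu uu_x+\nu e_x}{v}\Big)_x .
\end{gathered}
\end{equation}
Here $v$ is specific volume, $u$ velocity, $e$ internal energy, $E=e+u^2/2$,
and $p=\Gamma e/v$ with $\Gamma=\gamma-1$. The coefficients $\mu,\nu>0$ are
constant.

\subsection{Rescaled profile equations}
A reflection, a Galilean transformation, and a scaling that preserves $\gamma$
and $\nu/\mu$ reduce any shock layer to the case $s=-1$, $\mu=1$, $v_-=1$,
$u_-=0$; see \cite[\S2]{HLyZ}. The shocks are then parametrized by $v_+$, with
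$$
\frac{\Gamma}{\Gamma+2}<v_+<1,\qquad
e_-=\frac{(\Gamma+2)v_+-\Gamma}{2\Gamma(\Gamma+1)}>0 .
$$
From now on $v,u,e$ denote the profile. It satisfies $u=v-1$ and
$$
v'=v(v-1)+\Gamma(e-ve_-),\qquad
\nu e'=v\Big(e-e_--\frac{(v-1)^2}{2}+\Gamma e_-(v-1)\Big).
$$
We introduce the constants
$$
z=\frac1\nu,\qquad \theta=1-\frac\Gamma2,\qquad P=1+\Gamma e_-,\qquad
e_0=e_--\frac{(\Gamma e_-)^2}{2},
$$
and the functions
$$
\sigma=P-v,\qquad f=e-e_0,\qquad q=f-\frac{\sigma^2}{2}.
$$
The profile equations become
\begin{equation}\label{profile}
\sigma'=v\sigma-\Gamma e,\qquad e'=zvq .
\end{equation}
Thus $\sigma=p-u'/v$ is the normal stress, and $-q$ is the heat flux.
Differentiating, we find
\begin{equation}\label{second}
\sigma''=(v-\sigma)\sigma'-\Gamma e',\qquad q'=e'-\sigma\sigma',\qquad
\nu e''=-\sigma'q+v(e'-\sigma\sigma').
\end{equation}
The quantity $\sigma'+\Gamma q=P\sigma-(1+\Gamma/2)\sigma^2-\Gamma e_0$
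vanishes at both endstates, where $0<\sigma_-=\Gamma e_-<\sigma_+$. Hence
\begin{equation}\label{RH}
P=(1+\Gamma/2)(\sigma_-+\sigma_+),\qquad
\Gamma e_0=(1+\Gamma/2)\sigma_-\sigma_+>0 .
\end{equation}
In particular, $v-\gamma\sigma=(1+\Gamma/2)(\sigma_-+\sigma_+-2\sigma)$ is
positive at $-\infty$ and negative at $+\infty$.

By \cite{Gi}, the profile exists, is unique up to translation, converges
exponentially to its endstates, and lies between the isoclines of
\eqref{profile}. Thus $\sigma'\ge0$ and $q\ge0$. If one of these two functions
vanished at a point, it would have a minimum there, so by \eqref{second} the
other would vanish too and the profile would be constant. Therefore
$\sigma'>0$ and $q>0$. The functions $v,\sigma,e,f$ are bounded and bounded
away from zero.

\subsection{Bounds on the profile}
Define the positive dimensionless functions
\begin{equation}\label{dimless}
r=\frac{\sigma'}{v\sigma},\qquad k=\frac{\Gamma q}{v\sigma},\qquad
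\alpha=\frac{\Gamma\sigma}{2v},\qquad \beta=\frac{\Gamma e_0}{v\sigma}.
\end{equation}
The first equation of \eqref{profile} says that
$$
r+k+\alpha+\beta=1 .
$$
We shall also use
\begin{equation}\label{derived}
\begin{gathered}
p_1=\frac{\Gamma e}{v\sigma}=k+\alpha+\beta=1-r,\qquad
p_2=\frac{\Gamma f}{v\sigma}=k+\alpha,\\
y_i=\frac{k}{p_i},\qquad \varsigma=\frac\sigma v=\frac{2\alpha}{\Gamma},\qquad
g=p_1r-zk .
\end{gathered}
\end{equation}
Note that $k<y_1<y_2<1$, that $y_1=q/e$ and $y_2=q/f$, and that
\begin{equation}\label{derivs}
(\Gamma e/\sigma)'=-v^2g,\qquad v'=-v^2\varsigma r .
\end{equation}

\begin{lemma}\label{slopes}
The following hold at every point of every profile.
\begin{itemize}
\item[(i)] If $\nu\ge\gamma$, then $\Gamma r\le k\le(\nu-1)r$.
\item[(ii)] If $\nu\le\gamma$, then $(\nu-1)r\le k\le\Gamma r$.
\item[(iii)] If $\nu\le1$, then $(1+\Gamma/2)(1-\nu)zk\le\Gamma rP/v$.
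\end{itemize}
\end{lemma}

\begin{proof}
The ratio $R=q/\sigma'=k/(\Gamma r)$ is smooth and positive on $\R$. By
\eqref{second},
$$
R'=zvR(\Gamma R+1-\nu)+\sigma(R-1).
$$
Suppose that $R$ exceeds $R^*=\max\{1,(\nu-1)/\Gamma\}$ at some point. From
that point on $R'\ge zv_+\Gamma R(R-R^*)$, and $R$ blows up at a finite $x$.
Suppose next that $R<\min\{1,(\nu-1)/\Gamma\}$ at some point $x_1$. From that
point on $R'\le\sigma_-(R(x_1)-1)<0$, and $R$ reaches zero. Both are
impossible, which proves (i) and (ii).

For (iii), the ratio $T=e'/\sigma'=zvR$ satisfies
$$
T'=T(\Gamma e/v+\Gamma T)+zv\big((1-\nu)T-\sigma\big).
$$
If $(1-\nu)T>\sigma_+$ at some point, then $T'\ge\Gamma T^2$ from that point
on, which is again impossible. So $(1-\nu)T\le\sigma_+\le P/(1+\Gamma/2)$ by
\eqref{RH}, and this is (iii).
\end{proof}

\section{Evans function formulation}\label{formulation}

\subsection{Linearized integrated eigenvalue equations}
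Let $V,U,\mathcal E$ be antiderivatives of the perturbations of $v,u,E$, and put
$$
\eps=\mathcal E-uU,\qquad \Theta=\eps'-\sigma'U .
$$
Then $\Theta$ is the perturbation of $e$. The perturbations of the stress and
of $q$ are $(\Gamma\Theta-\sigma V'-U'')/v$ and $(\nu\Theta'-qV')/v$. In the
frame of the shock, the integrated eigenvalue equations of \cite[\S3.1]{HLyZ}
therefore read
\begin{equation}\label{evalue}
\begin{aligned}
\lambda V+V'&=U',\\
v(\lambda U+U')+\Gamma\Theta-\sigma V'&=U'',\\
v(\lambda\eps+\Theta+\sigma U')+qV'&=\nu\Theta' .
\end{aligned}
\end{equation}
We regard the linearized operator as acting in $L^2$, with domain
$H^1\times H^2\times H^2$. An eigenfunction with eigenvalue $\lambda\ne0$ gives
a nontrivial solution $(V,U,\eps)\in H^2$ of \eqref{evalue}. Indeed, the
equations are in conservation form, so the linearized flux multiplied by
$-1/\lambda$ is an antiderivative of the eigenfunction, and it lies in $L^2$.

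The Evans function $D(\lambda)$ is constructed in \cite[\S3]{HLyZ}. For
$\re\lambda\ge0$, $\lambda\neq0$, it vanishes exactly when \eqref{evalue} has a
nontrivial solution that decays exponentially at both ends. It extends
analytically to $\lambda=0$.

\subsection{Change of unknowns}
In analogy with \cite{H}, set
\begin{equation}\label{change}
W=U/\sigma,\qquad \Phi=\eps+qW,\qquad \Psi=\Phi'-qW' .
\end{equation}

\begin{lemma}\label{newvars}
If $(V,U,\eps)$ solves \eqref{evalue}, then
\begin{align}
\lambda V+V'&=(\sigma W)',\label{mass}\\
\lambda v\sigma W+v\sigma W'+\sigma\sigma'W+\Gamma\Psi-\sigma V'
&=\sigma W''+2\sigma'W',\label{mom}\\
\lambda v\Phi+\Big(v+\frac{\Gamma q}{\sigma}\Big)\Psi+2vfW'
&=\nu\Psi'+qW''+\frac{2q\sigma'}{\sigma}W'.\label{heat}
\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{mass} is the first equation of \eqref{evalue}. Since
$q'+\sigma\sigma'=e'$, we have $\Theta=\Psi-e'W$. Inserting this in the second
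equation and using the formula for $\sigma''$ in \eqref{second} gives
\eqref{mom}. Inserting it in the third equation and using the formula for $e''$
gives
$$
\lambda v(\Phi-qW)+v\Psi+v(\sigma^2+q)W'+q(V'-\sigma'W)=\nu\Psi'.
$$
Adding $q/\sigma$ times \eqref{mom}, and recalling that $\sigma^2+2q=2f$, we
obtain \eqref{heat}.
\end{proof}

\subsection{Zero frequency}
The next fact is standard, and holds for all $\gamma>1$ and $\nu>0$. We include
the short proof.

\begin{lemma}\label{zero}
The profile is a transverse connection, the jump $U_+-U_-$ is not in the span
of the outgoing characteristic directions, and $D(0)\ne0$.
\end{lemma}

\begin{proof}
At an endstate, the linearization of the profile equations has determinant
$zv(v-\gamma\sigma)$ and trace $v-\sigma+zv$. So the left endstate is a
repeller and the right one is a saddle, and the connection is transverse.

In the variables $(V,U,\eps)$, the flux Jacobian at an endstate is
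$$
\begin{pmatrix}1&-1&0\\-\sigma/v&1&\Gamma/v\\0&\sigma&1\end{pmatrix},
$$
with eigenvalues $1$ and $1\pm\sqrt{\gamma\sigma/v}$. At $-\infty$ all three
are positive, hence incoming. At $+\infty$ exactly one is negative. Its left
eigenvector is $l=(\sigma_+,\sqrt{\gamma\sigma_+v_+},-\Gamma)$, so the
outgoing directions span $\ker l$. In these variables the jump is
$J=(1-v_+)(-1,-1,\sigma_-)$, and $lJ<0$.

By the low-frequency description of the Evans function in \cite{MZ1},
$D(0)=0$ exactly when \eqref{evalue} with $\lambda=0$ has a nontrivial solution
that decays at $-\infty$ and converges at $+\infty$ to a constant vector in
$\ker l$. For such a solution $V'=U'$, and $(U',\Theta)$ solves the linearized
profile equations and decays at $+\infty$. Hence $(U',\Theta)=C(v',e')$.
Integrating from $-\infty$, we get $V=U=C(v-1)$ and
$\eps=C(e-e_--(v-1)^2/2)$. The limit at $+\infty$ is $CJ$, so $C=0$.
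\end{proof}

\section{The energy identity}\label{energy}

For complex numbers we write $F\cdot G=\re(F\bar G)$.

\subsection{General weights}

\begin{proposition}\label{identity}
Let $a,c,M$ be smooth real functions, bounded together with their derivatives.
Every $H^2$ solution of \eqref{evalue} satisfies
\begin{equation}\label{energyid}
\re\lambda\int_\R\Big(a|V|^2+av\sigma|W|^2+cv|\Phi|^2\Big)\dif x
+\int_\R\cQ\,\dif x=0,
\end{equation}
where
\begin{equation}\label{Q}
\begin{aligned}
\cQ={}&a\sigma|W'|^2+(1-\nu)cq\,W'\cdot\Phi'+\nu c|\Phi'|^2+m\,W'\cdot\Phi\\
&+\Big(\nu c'+cv+\frac{\Gamma cq}{\sigma}-M\Big)\Phi\cdot\Phi'
-\frac{M'}{2}|\Phi|^2\\
&+\cP|W|^2-\Gamma a'\,\Phi\cdot W-\frac{a'}{2}|V-\sigma W|^2
\end{aligned}
\end{equation}
and
\begin{align}
m&=(1-\nu)q(c'+zvc)+\frac{\Gamma c}{\sigma}(2ef-q^2)-\Gamma a,\label{m}\\
\cP&=\theta a\sigma\sigma'-\tfrac12a'(\Gamma e_0-\theta\sigma^2)
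-\tfrac12(\sigma a')'.\label{P}
\end{align}
\end{proposition}

\begin{proof}
Multiply \eqref{mass} by $\bar V$ and \eqref{mom} by $\bar W$, add, and take
real parts. Since $v\sigma-\sigma'-\Gamma q=\Gamma(e_0+\sigma^2/2)$, the result
is
\begin{equation}\label{local}
\re\lambda\,(|V|^2+v\sigma|W|^2)+\mathcal F'+\sigma|W'|^2
+\theta\sigma\sigma'|W|^2+\Gamma\Phi'\cdot W=0,
\end{equation}
with
$$
\mathcal F=\tfrac12|V-\sigma W|^2+\tfrac12(\Gamma e_0-\theta\sigma^2)|W|^2
-\sigma W\cdot W'.
$$
Multiply \eqref{local} by $a$ and integrate. We integrate by parts in
$a\mathcal F'$, then in $a'\sigma W\cdot W'$ and $\Gamma a\Phi'\cdot W$. This
produces $a\sigma|W'|^2-\Gamma aW'\cdot\Phi$ and the last line of \eqref{Q}.

Next multiply \eqref{heat} by $c\bar\Phi$, take real parts, and integrate.
Apart from the term in $\re\lambda$, the integrand is
$$
\nu\Psi\cdot(c\Phi)'+W'\cdot(cq\Phi)'
+c\Big[\Big(v+\frac{\Gamma q}{\sigma}\Big)\Psi
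+2\Big(vf-\frac{q\sigma'}{\sigma}\Big)W'\Big]\cdot\Phi .
$$
Substitute $\Psi=\Phi'-qW'$. The coefficients of $|\Phi'|^2$, $W'\cdot\Phi'$,
and $\Phi\cdot\Phi'$ are those of \eqref{Q} with $M=0$. Using
$q'=zvq-\sigma\sigma'$, we find that the coefficient of $W'\cdot\Phi$ is
$$
(1-\nu)q(c'+zvc)+\frac c\sigma\Big[(\sigma^2+2q)(v\sigma-\sigma')-\Gamma q^2\Big]
=m+\Gamma a .
$$
Add the two identities and subtract $\frac12\int(M|\Phi|^2)'\,\dif x=0$.
\end{proof}

\subsection{Choice of weights}
At the endstates $q=0$ and $\cQ$ has no undifferentiated terms. So $\cQ\ge0$
forces $a=\sigma ec$ and $M=cv$ there. The following weights meet these
conditions for every shock:
\begin{equation}\label{weights}
a=P+(2w-\Gamma)\frac e\sigma,\qquad c=\frac1e+\frac wf,\qquad
M=c\Big((1-h)\frac{\Gamma e}{\sigma}+hv\Big).
\end{equation}
We choose the constants $w$ and $h$ to be
$$
(w,h)=(\Gamma/2,\,1)\quad\text{if }\nu\le\gamma,\qquad
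(w,h)=(1,\,1/6)\quad\text{if }\nu>\gamma .
$$
For $0<\Gamma\le2$, both $a$ and $c$ are positive. Put $w_1=1$, $w_2=w$, and
$$
X=\sigma W'/\Gamma,\qquad Y=\Phi'/v .
$$

\begin{lemma}\label{normal}
With the weights \eqref{weights},
\begin{equation}\label{Qnormal}
\frac{\sigma}{\Gamma v}\cQ=a_0|X|^2+m_0\,X\cdot\Phi
+\sum_{i=1}^2\frac{w_i}{p_i}\cQ_i+\cQ_0 .
\end{equation}
Here $\cQ_0$ is $\sigma/(\Gamma v)$ times the last line of \eqref{Q},
$$
a_0=2\alpha+\Gamma r+2wp_1,\qquad m_0=k(2-y_1-wy_2)-\Gamma r,
$$
and
$$
\begin{aligned}
\cQ_i={}&\nu|Y|^2+(1-\nu)k\,X\cdot\big(Y+z(1-y_i)\Phi\big)
+\big((1-h)r+k-y_i\big)Y\cdot\Phi\\
&+\tfrac12\big(zy_i(p_1+hr)+(1-h)g+h\varsigma r\big)|\Phi|^2 .
\end{aligned}
$$
\end{lemma}

\begin{proof}
Since $P=\sigma+vr+\Gamma e/\sigma$, we have $\Gamma a=va_0$. From
\eqref{profile} and \eqref{derived},
$$
c=\frac{\Gamma}{v\sigma}\sum_i\frac{w_i}{p_i},\qquad
c'=-\frac{\Gamma z}{\sigma}\sum_i\frac{w_iy_i}{p_i},\qquad M=cv(p_1+hr),
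$$
and
$$
\frac{\Gamma c}{\sigma}(2ef-q^2)=v\big(2p_2+2wp_1-k(y_1+wy_2)\big)=v(a_0+m_0).
$$
Substitute these in \eqref{Q} and \eqref{m}, and use \eqref{derivs} to compute
$M'$.
\end{proof}

\section{Coercivity}\label{coercive}

The main estimate of the paper is the following pointwise bound.

\begin{proposition}\label{positive}
Let $0<\Gamma\le2$ and $0<\nu\le5$, and take the weights \eqref{weights}. Then
$a'\le0$ and $\cP\ge0$. Moreover, there is a continuous function $\chi>0$ such
that $\cQ\ge\chi(x)|\Phi|^2$ for all values of $V,W,W',\Phi,\Phi'$.
\end{proposition}

We treat the two choices of $(w,h)$ separately. In both, $\theta\ge0$. We use
repeatedly that $r+p_1=1$, so that $rp_1\le\frac14$ and both $r^2p_1$ and
$rp_1^2$ are at most $\frac4{27}$.

\subsection{The case $\nu\le\gamma$}
Here $w=\Gamma/2\le1$, $h=1$, and $a=P$. Thus $\cP=\theta P\sigma\sigma'\ge0$ and
$\cQ_0\ge0$. Also $a_0=\Gamma P/v\ge\Gamma$. Since $k\le\Gamma r$, we have
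$|m_0|\le\Gamma r$.

\medskip
{\bf 1. The cross terms in $\cQ_i$.}
Write $Y=z\zeta$. By Young's inequality,
$$
\big|(1-\nu)kX\cdot(Y+z(1-y_i)\Phi)\big|
\le\frac{zy_i}{3}|\zeta+(1-y_i)\Phi|^2+\frac34(\nu-1)^2zkp_i|X|^2 .
$$
After multiplication by $w_i/p_i$, the last terms add up to $\tau a_0|X|^2$,
where
\begin{equation}\label{tau}
\tau=\frac{3(1+w)(\nu-1)^2zk}{4a_0}.
\end{equation}
If $\nu\le1$, Lemma \ref{slopes}(iii) gives $\tau\le r$. If $1\le\nu\le\gamma$,
then $(1+w)(\nu-1)^2z/a_0\le(1+\Gamma/2)\Gamma/\gamma\le\frac43$, so
$\tau\le k$. In that case $k\le\frac23$, because $k\le2r$ and $k+r\le1$.

What remains of $\cQ_i$ is $zF_{1/3}+\frac12\varsigma r|\Phi|^2$, where, with
$y=y_i$,
$$
F_t=|\zeta|^2-ty|\zeta+(1-y)\Phi|^2-(y-k)\,\zeta\cdot\Phi+\tfrac y2|\Phi|^2 .
$$
Since $0<k<y<1$, we have $F_0\ge\frac y4|\Phi|^2$ and
$$
F_{1/2}=\big(1-\tfrac y2\big)|\zeta-y\Phi|^2+k(\zeta-y\Phi)\cdot\Phi+ky|\Phi|^2
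\ge\tfrac12ky|\Phi|^2 .
$$
Hence $F_{1/3}=\frac13F_0+\frac23F_{1/2}\ge(\frac16+\frac23k)\frac y2|\Phi|^2$.

\medskip
{\bf 2. The remaining cross term.}
We have
$$
(1-\tau)a_0|X|^2+m_0X\cdot\Phi\ge-\frac{wr^2}{2(1-\tau)}|\Phi|^2 .
$$
Also $w\varsigma r/p_2=r(1-y_2)\ge wr^2(1-y_2)$. Therefore
\begin{equation}\label{caseI}
\frac{\sigma}{\Gamma v}\cQ\ge
\Big[\Big(\frac16+\frac{2k}3\Big)K
-\frac{wr^2}{2}\Big(y_2+\frac{\tau}{1-\tau}\Big)\Big]|\Phi|^2,
\end{equation}
where
$$
K=\frac z2\sum_i\frac{w_iy_i}{p_i}
=\frac{zk}{2}\Big(\frac1{p_1^2}+\frac w{p_2^2}\Big)>0 .
$$
The arithmetic--geometric mean inequality gives
$K\ge z\sqrt w\,y_2/p_1\ge zwy_2/p_1$. We also have $K\ge zk(1+w)/(2p_1^2)$.
With \eqref{tau} and $a_0\ge2w$, this gives $w\tau\le\frac34(\nu-1)^2p_1^2K$.
So the term subtracted in \eqref{caseI} is at most $LK$, where
$$
L=\frac{\nu r^2p_1}{2}+\frac{3(\nu-1)^2r^2p_1^2}{8(1-\tau)} .
$$
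If $\nu\le1$, then $1-\tau\ge p_1$ and
$L\le\frac78r^2p_1\le\frac7{54}<\frac16$. If $1\le\nu\le\gamma$, Lemma
\ref{slopes}(ii) gives $\nu r\le k+r\le1$ and $(\nu-1)^2r^2\le2kr$. Since
$1-\tau\ge\frac13$ in this case,
$$
L\le\tfrac12rp_1+\tfrac94krp_1^2\le\tfrac18+\tfrac13k .
$$
In both cases the bracket in \eqref{caseI} is at least $K/27$. This proves
Proposition \ref{positive} for $\nu\le\gamma$.

\subsection{The case $\gamma<\nu\le5$}
Here $w=1$, $h=\frac16$, $a=P+2\theta e/\sigma$, and $\frac15\le z<1$. Put
$$
\delta=\alpha+\beta=p_1-k,\qquad j=(1-z)r-zk .
$$
Lemma \ref{slopes}(i) gives $j\ge0$. From $r+k+\delta=1$ we obtain
\begin{equation}\label{gj}
r-z=j-z\delta,\qquad g=p_1j+z\delta r .
\end{equation}
In particular $0<g\le p_1r$, and $a'\le0$ by \eqref{derivs}.

\medskip
{\bf 1. The terms containing $V$ and $W$.}
We claim that $\cP\ge0$ and
\begin{equation}\label{Q0}
\cQ_0\ge-\tfrac56\theta r|\Phi|^2 .
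\end{equation}
Let $G=e\sigma'/\sigma-e'=v^2\sigma g/\Gamma$, so that $\sigma a'=-2\theta G$.
Since $\sigma'/\sigma=v-\Gamma e/\sigma$, we have
$(\sigma'/\sigma)'=\Gamma G/\sigma-\sigma'$. Together with \eqref{second}, this
gives
$$
G'=\frac{\Gamma eG}{\sigma}-e\sigma'+zv\sigma\sigma'
+e'\Big(\frac{\sigma'}{\sigma}+\frac{\sigma'}{v}-zv\Big).
$$
Substitution in \eqref{P} yields
$$
\cP=\theta\Big[\frac{\Gamma(e+e_0)G}{\sigma}
+\Big(P\sigma+zv\sigma-\frac{\Gamma e}{2}\Big)\sigma'
+e'\Big(\frac{\sigma'}{\sigma}-zv+\frac{\sigma'}{v}+\theta\sigma\Big)\Big].
$$
We use $P\sigma-\Gamma e/2\ge v\sigma/2$ and discard the other nonnegative terms
in the two large parentheses, except for $\sigma'/\sigma$. This gives
$$
\cP\ge\frac{\theta v^3\sigma}{\Gamma}\big[(p_1+\beta)g+\alpha r+zk(r-z)\big]
\ge\frac{\theta v^3\sigma}{\Gamma}N,
$$
where we used $r\ge g$ and set $N=(p_1+\delta)g+zk(r-z)$. By \eqref{gj},
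$$
N=(1+z)\delta g+(p_1^2+zk)j>0 .
$$
Using \eqref{gj} again, with $p_1=k+\delta$, $g\le p_1r\le r$, and
$j\le(1-z)r$, we find
$$
\begin{aligned}
(1+z)g^2&=gp_1j+zgkj+zg\delta j+z(1+z)\delta rg\\
&\le(p_1^2+zk)rj+2z\delta rg\le rN .
\end{aligned}
$$
Set $Z=v\sigma W/\Gamma$. Since $a'\le0$,
$$
\cQ_0\ge\theta\big(N|Z|^2+2g\,\Phi\cdot Z\big)\ge-\frac{\theta g^2}{N}|\Phi|^2
\ge-\frac{\theta r}{1+z}|\Phi|^2 .
$$
As $z\ge\frac15$, this proves \eqref{Q0}.

\medskip
{\bf 2. Reduction to a scalar inequality.}
Define
$$
c_0=\frac1{p_1}+\frac1{p_2},\qquad
\omega_i=\frac{1}{c_0p_i}=\frac{y_i}{y_1+y_2},\qquad
\bar y=\omega_1y_1+\omega_2y_2,
$$
and
$$
b=\omega_2y_2\beta+\tfrac16\bar yr .
$$
Then $\omega_1+\omega_2=1$, $kc_0=y_1+y_2$, and $1/c_0\le p_1/2$. Also
$\bar yp_1=k+\omega_2y_2\beta$, so that $\bar y(p_1+r/6)=k+b$. By
\eqref{Qnormal} and \eqref{Q0},
$$
\frac{\sigma}{\Gamma v}\cQ\ge a_0|X|^2-(\nu-1)kc_0\,X\cdot Y+m_1X\cdot\Phi
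+c_0\big(\nu|Y|^2+B\,Y\cdot\Phi+\Pi|\Phi|^2\big),
$$
where
$$
\begin{aligned}
a_0&=2k+2(p_1-k)+2(p_2-k)+\Gamma r,\\
m_1&=\textstyle\sum_iy_i(1-y_i)(p_i-1+z)-\Gamma r,\\
B&=\tfrac56r+k-\bar y=\tfrac56r(1-\bar y)-b,\\
2\Pi&=z(k+b)+\tfrac56g+\tfrac16\varsigma r-\tfrac56\theta p_1r
=zb+\tfrac16zk+\tfrac16\varsigma r+\tfrac5{12}\Gamma p_1r .
\end{aligned}
$$
We complete four squares in $X$. The first term of $a_0$ is paired with
$X\cdot Y$, and the other three are paired with the three terms of $m_1$:
$$
\begin{aligned}
2k|X|^2-(\nu-1)kc_0X\cdot Y&\ge-\tfrac18c_0(\nu-1)^2(y_1+y_2)|Y|^2,\\
\textstyle\sum_i\big[2(p_i-k)|X|^2+y_i(1-y_i)(p_i-1+z)X\cdot\Phi\big]
&\ge-\tfrac12c_0S|\Phi|^2,\\
\Gamma r|X|^2-\Gamma rX\cdot\Phi&\ge-\tfrac18c_0\Gamma p_1r|\Phi|^2 .
\end{aligned}
$$
Here we used $p_i-k=p_i(1-y_i)$ and set
$$
S=\tfrac14\sum_i\omega_iy_i^2(1-y_i)(p_i-1+z)^2 .
$$
The coefficient of $|Y|^2$ that remains is $c_0A$, with
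$A=\nu-\frac18(\nu-1)^2(y_1+y_2)$. For $1\le\nu\le5$ we have
$(\nu-1)^2\le4(\nu-1)$ and $(\nu-1)^2\le\frac{16}5\nu$. Hence
\begin{equation}\label{A}
A\ge1,\qquad A\ge\tfrac\nu5(5-2y_1-2y_2).
\end{equation}
Minimizing over $Y$ and discarding $(\frac5{12}-\frac14)\Gamma p_1r$, we obtain
$$
\frac{\sigma}{\Gamma v}\cQ\ge\frac{c_0}{2}
\Big(zb+\frac{zk}{6}+\frac{\varsigma r}{6}-S-\frac{B^2}{2A}\Big)|\Phi|^2 .
$$
It therefore suffices to prove that
\begin{equation}\label{goal}
S+\frac{B^2}{2A}\le zb+\frac{zk}{16}+\frac{\varsigma r}{6}.
\end{equation}

\medskip
{\bf 3. Estimate of $S$.}
Lemma \ref{slopes}(i) has two consequences. From $k\le(\nu-1)r$ and $k+r\le1$
we get $k\le1-z$, so $zk\le\frac14$. From $k\ge\Gamma r$ we get
$\varsigma\ge2\alpha r/k$, that is,
\begin{equation}\label{vs}
r^2(1-y_2)\le\tfrac12y_2\,\varsigma r .
\end{equation}
Since $p_i-1+z=zp_i-(1-z)(1-p_i)$ is a difference of positive numbers, its
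square is at most $z^2p_i^2+(1-z)^2(1-p_i)^2$. The first of these terms
contributes at most $z^2k^2/4\le zk/16$ to $S$. For the second, use $1-p_1=r$
and $1-p_2=r+\beta$ to write
$$
\sum_i\omega_iy_i^2(1-y_i)(1-p_i)^2=S_1+S_2+S_3,
$$
where
$$
\begin{gathered}
S_1=r^2(1-y_2)\textstyle\sum_i\omega_iy_i^2,\qquad
S_2=r^2\omega_1y_1^2(y_2-y_1),\\
S_3=\omega_2y_2^2(1-y_2)\beta(\beta+2r).
\end{gathered}
$$
By \eqref{vs}, $S_1\le\frac12\varsigma r$. Next,
$y_1^3(y_2-y_1)\le\frac4{27}y_1y_2\le\frac2{27}(y_1^2+y_2^2)$, so
$$
S_2\le\tfrac2{27}r^2\bar y\le\tfrac r2\cdot\tfrac16\bar yr .
$$
Finally, $\beta\le p_1$ and $y_2(1-y_2)\le\frac14$ give
$S_3\le\big(p_1(1-y_2)+\frac r2\big)\omega_2y_2\beta$. The factor
$\frac14(1-z)^2$ is at most $\frac4{25}$ and at most $\frac45z$. We use the first
bound for $S_1$ and the second for $S_2+S_3$, and conclude that
\begin{equation}\label{S}
S\le\frac{zk}{16}+\frac{2}{25}\varsigma r
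+\frac45\Big(p_1(1-y_2)+\frac r2\Big)zb .
\end{equation}

\medskip
{\bf 4. Estimate of $B$.}
Suppose first that $B\le0$. Then $|B|\le b$. Since $y_2\beta=p_1(y_2-y_1)$, we
have $b\le p_1(y_2-y_1)+r/6$. Moreover $5-2y_1-2y_2\ge1$ and
$$
y_2(5-2y_1-2y_2)-3(y_2-y_1)=2y_2(1-y_2)+y_1(3-2y_2)\ge0 .
$$
The second bound in \eqref{A} now gives
$$
\frac{B^2}{2A}\le\frac{5b}{2(5-2y_1-2y_2)}\,zb
\le\Big(\frac56p_1y_2+\frac5{12}r\Big)zb .
$$
When this is added to \eqref{S}, the coefficient of $zb$ is at most
$\frac56p_1+\frac{49}{60}r<1$. This proves \eqref{goal}.

Suppose now that $B>0$. We have $\bar y\ge\frac45y_2$, because
$5y_1^2-4y_1y_2+y_2^2\ge0$. Hence $ry_2\le\frac{15}2b$ and
$$
B\le r\big(\tfrac56-\bar y\big)\le\tfrac56r(1-y_2)+\tfrac1{30}ry_2 .
$$
By \eqref{vs}, $r^2(1-y_2)^2\le\frac18\varsigma r$. Using $A\ge1$ and the
inequality $(t_1+t_2)^2\le\frac32t_1^2+3t_2^2$, we obtain
$$
\frac{B^2}{2A}\le\frac{25}{48}r^2(1-y_2)^2+\frac{r^2y_2^2}{600}
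\le\frac{25}{384}\varsigma r+\frac{b}{80}
\le\frac{25}{384}\varsigma r+\frac{zb}{16}.
$$
Since $\frac2{25}+\frac{25}{384}<\frac16$ and $\frac45+\frac1{16}<1$, adding
\eqref{S} again gives \eqref{goal}. This completes the proof of Proposition
\ref{positive}. \qed

\section{Proof of the main results}\label{proofs}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\re\lambda\ge0$, $\lambda\ne0$, and let $(V,U,\eps)\in H^2$ solve
\eqref{evalue}. The weights \eqref{weights} are admissible in Proposition
\ref{identity}, since $\sigma$, $e$, and $f$ are bounded away from zero. As $a$
and $c$ are positive, \eqref{energyid} gives $\int\cQ\,\dif x\le0$. By
Proposition \ref{positive}, $\Phi\equiv0$. Because $a'\le0$ and $\cP\ge0$, formula
\eqref{Q} then gives $\cQ\ge a\sigma|W'|^2$. So $W$ is constant, and
$W\equiv0$ since $W\in L^2$. Thus $U=\eps=0$, and \eqref{mass} gives
$V=Ce^{-\lambda x}$, which lies in $L^2$ only if $C=0$.

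Hence $\lambda$ is neither an eigenvalue nor a zero of $D$. Finally,
$D(0)\neq0$ by Lemma \ref{zero}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{nonlinear}]
Mascia and Zumbrun \cite{MZ2} prove the stated estimate for Lax shock profiles
of any amplitude, in a class of hyperbolic--parabolic systems that includes
\eqref{ns}, under three conditions. The linearized operator must have no
eigenvalue in $\{\re\lambda\ge0\}\setminus\{0\}$, the profile must be a
transverse connection, and the jump $U_+-U_-$ must be independent of the
outgoing characteristic directions. These conditions hold by Theorem
\ref{main} and Lemma \ref{zero}.
\end{proof}

\end{document}
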